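# The bootstrap beyond the central limit theorem: minimax rate and critical dimension over convex sets

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine how accurately the distribution of a sample mean in $\mathbb R^d$ can be estimated on convex sets, and we show that Efron's bootstrap attains this accuracy. Under moment conditions of order six, with no symmetry or smoothness assumptions, the bootstrap estimates the probability of each convex set with root mean square error at most $Cd^{3/4}/\sqrt n$. No estimator has a worst-case error of smaller order. The optimal rate of the normal approximation is $d/\sqrt n$. Hence, for $n^{1/2}\ll d\ll n^{2/3}$, the bootstrap is consistent although the central limit theorem can fail. At $d\asymp n^{2/3}$ consistent estimation becomes impossible, even for independent Bernoulli coordinates. The main tool is a structure theorem: up to an error $Cd^{3/4}/\sqrt n$ on convex sets, the sum contains an independent Gaussian component carrying a fixed fraction of its covariance. The bounds have no logarithmic factors.

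*MSC:* Primary 62E17, 62F40; secondary 60F05, 62C20.

*Keywords:* bootstrap, convex sets, dependence on dimension, higher-order accuracy, minimax rate, moment matching.

## 1. Introduction

The bootstrap is due to Efron (1979). Its consistency for the mean was derived from the central limit theorem by Bickel and Freedman (1981) and Singh (1981). Edgeworth expansions explain why it can be more accurate than the normal approximation: it reproduces the skewness term (Hall, 1992). Beran (1982) proved that it is asymptotically minimax for regular statistics. In this theory the bootstrap refines the normal approximation without extending its range. Indeed, the two are valid under the same conditions for empirical processes (Giné and Zinn, 1990) and for triangular arrays of real linear statistics (Mammen, 1992).

We now recall what is known when the dimension grows. Let $X_1,\dots,X_n$ be i.i.d. in $\mathbb R^d$ with law $P$, mean $\mu$ and nonsingular covariance $\Sigma$. Put
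$$S_n=\sqrt n(\bar X-\mu),\qquad Y=\Sigma^{-1/2}(X_1-\mu).$$
Let $\mathscr C$ be the class of convex Borel sets, and let
$$\Delta_{\mathscr C}(V,V')=\sup_{A\in\mathscr C}|\mathbb P(V\in A)-\mathbb P(V'\in A)|.$$
Bentkus (2003) bounded the distance from $S_n$ to $\mathcal N(0,\Sigma)$ by $Cd^{1/4}\mathbb E\|Y\|^3/\sqrt n$, and Ling (2026) removed the factor $d^{1/4}$. Fourth-moment bounds were obtained by Fang and Koike (2024) and by Cai, Yang and Zhang (2026). Zhilova (2026) proved
$$\Delta_{\mathscr C}\big(S_n,\mathcal N(0,\Sigma)\big)\le C\big(\mathbb E\|Y\|^4/n\big)^{1/2}\tag{1.1}$$
and showed that the order $\min\{1,d/\sqrt n\}$ is attained by a law with $\|Y\|=\sqrt d$. The range of the central limit theorem over $\mathscr C$ is therefore exactly $d=o(\sqrt n)$. The obstruction is skewness: the first Edgeworth term has size $\|\mathbb EY^{\otimes3}\|_{\mathrm F}/\sqrt n$, which can be of order $d/\sqrt n$.

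Since resampling reproduces this term, one may ask whether the bootstrap works beyond $d=\sqrt n$, and how far. Zhilova (2020, 2022) studied its higher-order accuracy over Euclidean balls in finite samples. The general bootstrap bound in Zhilova (2022, Theorem 5.1) is of order $d/\sqrt n$ up to logarithms. The faster rates in those papers assume that the summands share several moments with a law having a Gaussian component. For centered balls, Fang and Koike (2024) reach $d=o(n)$ through a normal approximation that holds in the same range, and they remark that resampling may give no gain in the dimension.

Gains are known for particular statistics, such as maxima (Deng and Zhang, 2020; Koike, 2024) and regression M-estimators (Mammen, 1989). We know of no bootstrap theorem for general convex sets in a regime where the central limit theorem fails. In that regime the Edgeworth correction is not small, and Gaussian anti-concentration inequalities can no longer be transferred to $S_n$.

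### 1.1. Contribution and structure of the paper

The main results are Theorems 4.1 and 5.1. They show that, under the moment condition (2.1),

> the minimax error for estimating $\mathbb P(S_n\in A)$, $A\in\mathscr C$, is of order $\min\{1,d^{3/4}/\sqrt n\}$, and Efron's bootstrap attains it.

The critical dimension is thus $n^{2/3}$ for the bootstrap, against $n^{1/2}$ for the normal approximation. Theorem 5.2 exhibits both thresholds in a model with independent Bernoulli coordinates.

Section 2 states the two approximation theorems on which this rests, and Section 3 explains their proof. Section 4 treats the bootstrap, Section 5 gives the lower bounds, and Section 6 applies the results to confidence sets and score tests. Section 7 collects auxiliary statements. The proofs are in Sections 8 and 9.

### 1.2. Notation

We write $\|\cdot\|$ for the Euclidean and operator norms and $\|\cdot\|_{\mathrm F}$ for the Frobenius norm of a tensor. The vector $Z\sim\mathcal N(0,I)$ and the scalar $g\sim\mathcal N(0,1)$ are independent of all other variables. For $q:\mathbb R\to\mathbb R$, put $\|q\|_p=(\mathbb E|q(g)|^p)^{1/p}$.

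Gaussian smoothing is denoted by $G_Vf(x)=\mathbb Ef(x+V^{1/2}Z)$, with $G_t=G_{tI}$, and $\partial_y$ is the derivative along $y$. The polynomials $H_k(a,b)$ are defined by
$$e^{as+bs^2/2}=\sum_{k\ge0}H_k(a,b)s^k/k!,$$
so that $H_k(a):=H_k(a,-1)$ are the Hermite polynomials. The letters $C,c$ denote positive absolute constants.

## 2. Higher-order approximation bounds

For $K\ge1$, let $\mathcal P_d(K)$ be the set of laws on $\mathbb R^d$ with nonsingular covariance whose standardized version $Y$ satisfies
$$\mathbb E\|Y\|^6\le K^4d^3,\qquad \Big\|\mathbb E\big[YY^T\mathbf 1\{\|Y\|>K\sqrt d\}\big]\Big\|\le\frac14.\tag{2.1}$$
Throughout the paper,
$$\varepsilon=Kd^{3/4}/\sqrt n.$$

**Remark 2.1.** Condition (2.1) holds if $\|Y\|\le K\sqrt d$. By Markov's inequality it also holds if
$$\sup_{\|u\|=1}\mathbb E\big[\|Y\|^4\langle Y,u\rangle^2\big]\le K^4d^2/4.\tag{2.2}$$
In particular, it holds with $K=(4m_6)^{1/4}$ if $\mathbb E\langle Y,u\rangle^6\le m_6$ for all unit $u$. The condition is affine invariant. It allows lattice laws, dependent coordinates and skewness of the maximal order.

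**Theorem 2.1 (Gaussian component).** *For every $P\in\mathcal P_d(K)$ and every $n$ there is a random vector $U$, independent of $Z$, such that*
$$\Delta_{\mathscr C}\big(S_n,\;U+\tfrac1{32}\Sigma^{1/2}Z\big)\le C\varepsilon.$$

**Theorem 2.2 (Three matching moments).** *Let $P,P'\in\mathcal P_d(K)$ have the same central moments of orders two and three, and let $S_n,S_n'$ be the corresponding normalized sums. Then $\Delta_{\mathscr C}(S_n,S_n')\le C\varepsilon$.*

**Remark 2.2.** Neither sum has to be close to a Gaussian vector. Theorem 2.2 of Zhilova (2022) compares two such sums over balls, with an error of order $d/\sqrt n$. Theorem 4.1 of that paper has the order $d^{3/4}/\sqrt n$ over balls, for symmetric summands that share five moments with a law having a Gaussian component. Here the Gaussian component is part of the conclusion.

## 3. Proof technique

The main work is in Theorem 2.1. After truncation and standardization it concerns a sum $W$ of i.i.d. vectors $\xi_i$ with $\operatorname{Var}W=I$ and $\|\xi_i\|\le h\asymp K\sqrt{d/n}$, and the required error is $d^{1/4}h$. The proof of (1.1) in Zhilova (2026) also produces a Gaussian component before expanding. It does so through a conditional central limit theorem, whose error $\sqrt d\,h$ is too large here. Our construction has three parts.

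*Convex test functions.* We first compare expectations of convex functions whose gradients form a set of bounded Gaussian width, a measure of complexity used by Eldan (2018). For these functions the error is $O(h^2)$. Every convex set is a sublevel set of such a function, chosen so that the level is approached within $s$ with probability $O(s\sqrt d)$. The error for sets is then of order $\min_s(h^2/s+s\sqrt d)\asymp d^{1/4}h$.

*A small Gaussian component.* We replace a fraction of order $h$ of the summands by vectors with a Gaussian part and the same three moments, as in Zhilova (2020, 2022). Each Taylor remainder can be written as $\mathbb E\langle\nabla\phi,\Psi\rangle$ for a vector field $\Psi$. The gradient of a convex function is controlled by its differences. This allows an induction in the manner of Bentkus (2003), and it avoids logarithmic losses.

*Amplification.* Once a Gaussian component with covariance $V\succeq chI$ is present, we replace a summand $\xi$ by $a\xi$ and simultaneously $V$ by $V+b\,\xi\xi^T$. The random scalars $a,b$ satisfy $\mathbb EH_k(a,b)=1$ for $2\le k\le14$, so that fourteen moments are preserved. For $b\ge0$ these equations force $b=0$. If $b$ may take negative values, they have a solution with $\mathbb Eb=1/2$. The Gaussian component then grows to constant size at a negligible cost.

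With this component available, Theorem 2.2 follows by Lindeberg's replacement. For the bootstrap, we write the mean square error as an expectation over two resamples, following Hoeffding (1952) (see also Bücher and Kojadinovic, 2019). We then match three moments in $\mathbb R^{2d}$.

## 4. Bootstrap approximation

Let $X_1^*,X_2^*,\dots$ be independent draws from the empirical law of $X_1,\dots,X_n$. Let $\mathbb P^*$ and $\mathbb E^*$ denote probability and expectation given the data, and put
$$S_n^*=n^{-1/2}\sum_{j=1}^n(X_j^*-\bar X).$$

**Theorem 4.1.** *For all $n,d\ge1$, $K\ge1$ and $P\in\mathcal P_d(K)$,*
$$\sup_{A\in\mathscr C}\Big(\mathbb E\big|\mathbb P^*(S_n^*\in A)-\mathbb P(S_n\in A)\big|^2\Big)^{1/2}\le C\,\frac{Kd^{3/4}}{\sqrt n}.$$

**Remark 4.1.** The proof gives the same bound for the multiplier bootstrap with centered Poisson(1) weights.

**Remark 4.2.** The supremum stands outside the expectation, unlike the supremum over balls in Zhilova (2022, Theorem 5.1). The set may depend on $n$ and $P$, but not on the data. Data-dependent levels of a given statistic are treated in Section 6. We have not made $C$ explicit, and we do not know whether the second condition in (2.1) can be dropped.

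## 5. Optimality of the error rate and of the dimension

Below, $\hat\theta$ ranges over all estimators based on $X_1,\dots,X_n$.

**Theorem 5.1.** *Let $A=\{x:|x_1|\le1\}$. For all $n,d\ge1$ and $K\ge4$,*
$$\inf_{\hat\theta}\sup_{P\in\mathcal P_d(K)}\mathbb E\big|\hat\theta-\mathbb P(S_n\in A)\big|\ge c\min\{1,\varepsilon\}.$$

Fix $K\ge4$. By Theorems 4.1 and 5.1, the bootstrap is uniformly consistent over $\mathcal P_d(K)$ and $\mathscr C$ if and only if $d=o(n^{2/3})$, and no other method has a larger range.

The proof of Theorem 5.1 uses rare large observations. The next result shows that the threshold does not depend on them. For $d\ge4$, let $\mathcal B_d$ be the set of laws with independent Bernoulli coordinates whose success probabilities lie in $[1/(2d),2/d]$.

**Theorem 5.2.** *We have $\mathcal B_d\subset\mathcal P_d(K_0)$ for an absolute constant $K_0$. Let $n\to\infty$ and $d=o(n)$.*

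*(i) If $d/\sqrt n\to\infty$ and all success probabilities equal $1/d$, there are convex sets $A_n$ with*
$$\mathbb P(S_n\in A_n)\to0,\qquad \mathbb P(S_n\in-A_n)\to1.$$

*(ii) If $\liminf d/n^{2/3}>0$, there are convex sets $A_n$ with*
$$\liminf_{n\to\infty}\ \inf_{\hat\theta}\sup_{P\in\mathcal B_d}\mathbb E\big|\hat\theta-\mathbb P(S_n\in A_n)\big|>0.$$

**Remark 5.1.** Part (i) is a variant of the simplex example of Zhilova (2026). It shows that for $n^{1/2}\ll d\ll n^{2/3}$ every centrally symmetric approximation errs by at least $1/2-o(1)$ on $A_n$ or on $-A_n$. This includes centered normal laws with any known or estimated covariance, and the Gaussian and Rademacher multiplier bootstraps. Efron's bootstrap is consistent in this range.

Part (ii) accumulates over many coordinates the lattice effect that Singh (1981) observed for the bootstrap in dimension one. It uses priors with matching moments, as in Cai and Low (2011). Special families of sets, such as centered balls, can allow larger $d$.

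## 6. Confidence sets and score tests

Let $f:\mathbb R^d\to\mathbb R$ be a convex function whose set of minimizers has empty interior, for example any norm. For $\alpha\in(0,1)$ put
$$q_\alpha^*=\inf\{t:\mathbb P^*(f(S_n^*)\le t)\ge1-\alpha\}.$$

**Corollary 6.1.** *For $P\in\mathcal P_d(K)$,*
$$\big|\mathbb P(f(S_n)\le q_\alpha^*)-(1-\alpha)\big|\le C\varepsilon^{2/3}.$$

Thus $\{m:f(\sqrt n(\bar X-m))\le q^*_\alpha\}$ is an asymptotically exact confidence set for $\mu$ when $d=o(n^{2/3})$ and $K$ is bounded, uniformly in $f$. We do not claim that the power $2/3$ of $\varepsilon$ is sharp.

In particular, let $X_i$ be the scores at $\theta'$ of a possibly misspecified model. They have mean zero under the hypothesis that $\theta'$ is the pseudo-true parameter. If their law lies in $\mathcal P_d(K)$, the test that rejects when $f(\sqrt n\bar X)>q_\alpha^*$ has level $\alpha+O(\varepsilon^{2/3})$. This extends the bootstrap score test of Zhilova (2022) to arbitrary norms and to the larger range of $d$.

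## 7. Statements used in the proofs

We use the hypercontractive bound $\|H_j\|_p\le(p-1)^{j/2}\sqrt{j!}$ for $p\ge2$ (Janson, 1997, Chapter 5). The first lemma is a standard consequence of the orthogonality of Hermite polynomials.

**Lemma 7.1.** *Let $k\ge1$. If $|f|\le1$, then $\|\nabla^kG_tf\|_{\mathrm F}\le\sqrt{k!}\,t^{-k/2}$. If $f$ is $L$-Lipschitz and $V\succeq tI$, then*
$$|\partial_y^kG_Vf|\le L\sqrt{(k-1)!}\,\|y\|^kt^{-(k-1)/2}.$$

**Lemma 7.2.** *Let $p\ge2$, $\|q\|_p<\infty$ and $\mathbb Eq(g)=0$. Define*
$$q^\sharp(z)=\int_0^{\pi/2}\mathbb E\big[g\,q(z\cos\omega+g\sin\omega)\big]\,d\omega.$$
*Then $\|q^\sharp\|_p\le\frac\pi2\|q\|_p$ and $\mathbb Eq^\sharp(g)=\mathbb E[g\,q(g)]$. Moreover, $\mathbb E[F(g)q(g)]=\mathbb E[F'(g)q^\sharp(g)]$ whenever $F,F'$ are square integrable.*

*Proof.* The norm bound follows from the Cauchy–Schwarz and Jensen inequalities. The identities follow from $H_j^\sharp=H_{j-1}$. ∎

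The next lemma is a form of the matrix Freedman inequality (Tropp, 2011).

**Lemma 7.3.** *Let $\Xi_i$ be i.i.d. symmetric $d\times d$ matrices with $\|\Xi_i\|\le r$ and $\mathbb E\Xi_i^2\preceq vI$. For $0<\theta\le1/(2r)$ and $x>0$,*
$$\mathbb P\Big(\lambda_{\max}\Big(\sum_{i\le j}(\Xi_i-\mathbb E\Xi_i)\Big)\ge x+j\theta v\ \text{ for some } j\Big)\le de^{-\theta x}.$$

*Proof.* We have $\mathbb Ee^{\theta(\Xi_i-\mathbb E\Xi_i)}\preceq(1+\theta^2v)I$. By the Golden–Thompson inequality, $e^{-j\theta^2v}\operatorname{tr}\exp\{\theta\sum_{i\le j}(\Xi_i-\mathbb E\Xi_i)\}$ is a supermartingale. Apply the maximal inequality. ∎

Call $f$ a *smooth test function* if $f=G_{1/1024}f_0$ with $|f_0|\le1$.

**Lemma 7.4.** *Let $X_i$ and $X_i'$ be two i.i.d. sequences of centered vectors, in any dimension, with identity covariance and equal third moments. Put $L=n^{-2}\mathbb E(\|X_1\|^6+\|X_1'\|^6)$. For $m\le n$ and every smooth test function $f$,*
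$$\Big|\mathbb Ef\Big(\sum_{i\le m}X_i/\sqrt n\Big)-\mathbb Ef\Big(\sum_{i\le m}X_i'/\sqrt n\Big)\Big|\le C\sqrt L.$$

*Proof.* We may assume $L\le1$. Replace one summand at a time and expand to order five. By Lemma 7.1, each replacement costs at most the sum over $\zeta\in\{X_1/\sqrt n,X_1'/\sqrt n\}$ of
$$C\big(\|\mathbb E\zeta^{\otimes4}\|_{\mathrm F}+\|\mathbb E\zeta^{\otimes5}\|_{\mathrm F}+\mathbb E\|\zeta\|^6\big).$$
Let $\tilde\zeta$ be an independent copy of $\zeta$. Since $2\|\zeta\|^2\|\tilde\zeta\|^2\le\|\zeta\|^4+\|\tilde\zeta\|^4$,
$$\|\mathbb E\zeta^{\otimes4}\|_{\mathrm F}^2=\mathbb E\langle\zeta,\tilde\zeta\rangle^4\le\mathbb E\big[\langle\zeta,\tilde\zeta\rangle^2\|\zeta\|^4\big]=n^{-1}\mathbb E\|\zeta\|^6\le L/n^2.$$
The part of $\mathbb E\zeta^{\otimes5}$ coming from $\{\|\zeta\|\le1\}$ also has squared norm at most $\mathbb E\langle\zeta,\tilde\zeta\rangle^4$. The remaining part has norm at most $\mathbb E\|\zeta\|^6\le L/n$. Sum over the $m$ replacements. ∎

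## 8. Proofs for Section 2

In Sections 8.1 and 8.2, the vectors $\xi,\xi_1,\xi_2,\dots$ are i.i.d. with
$$\mathbb E\xi=0,\qquad n\,\mathbb E\xi\xi^T=I,\qquad\|\xi\|\le h\le h_0,\qquad d\le h^{-4},\tag{8.1}$$
where $h_0$ is a small absolute constant. Taking traces gives $1/n\le h^2/d$. Put $W_m=\xi_1+\dots+\xi_m$ and $W=W_n$.

### 8.1. Convex functions

Let $\mathcal F$ be the class of convex $\phi:\mathbb R^d\to\mathbb R$ for which there is a sublinear function $w\ge0$ with
$$\phi(x+y)-\phi(x)\le w(y)\quad\text{for all }x,y,\qquad\mathbb Ew(Z)\le1.$$
If $\phi\in\mathcal F$ and $B$ is an integrable random vector, then $\mathbb E\phi(\cdot+B)\in\mathcal F$. Every subgradient $u$ of $\phi$ satisfies $\langle u,y\rangle\le w(y)$. Hence $\mathbb E\langle u,Z\rangle_+\le1$, and $\phi$ is $\sqrt{2\pi}$-Lipschitz. Also,
$$0\le G_t\phi-\phi\le\sqrt t,\qquad\operatorname{tr}\nabla^2G_t\phi(x)=t^{-1/2}\,\mathbb E\langle\nabla\phi(x+\sqrt tZ),Z\rangle\le t^{-1/2}.\tag{8.2}$$

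**Proposition 8.1.** *Under (8.1) there is a centered random vector $U$ with $\mathbb E\|U\|^2\le Cd$ such that $\widetilde W=U+Z/4$ satisfies*
$$\sup_{\phi\in\mathcal F}|\mathbb E\phi(W)-\mathbb E\phi(\widetilde W)|\le Ch^2.$$

The proof uses two lemmas.

**Lemma 8.2.** *There is a finitely supported random pair $(a,b)$ with $\mathbb Eb=1/2$ and $\mathbb EH_k(a,b)=1$ for $2\le k\le14$.*

*Proof.* Otherwise $(1/2,1,\dots,1)$ lies outside the convex hull of the points $(b,H_2(a,b),\dots,H_{14}(a,b))$. There is then a nonzero vector $(c_1,\dots,c_{14})$ with
$$c_1b+\sum_{k\ge2}c_kH_k(a,b)\ge \frac{c_1}2+\sum_{k\ge2}c_k\qquad\text{for all }(a,b)\in\mathbb R^2.$$
We have $H_k(sa,-s^2)=s^kH_k(a)$, and each $H_k$ takes both signs. Letting $s\to\infty$ shows that $c_k=0$ for $k\ge3$. Since $H_2(a,b)=a^2+b$ and $b$ is arbitrary, $c_1=-c_2$. Then $c_2a^2\ge c_2/2$ for all $a$, so $c_2=0$. This is a contradiction. ∎

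For the second lemma, let $\nu$ be a measure on an index set. To each index attach, measurably, a unit vector $v$ and a smooth function $\psi:\mathbb R\to\mathbb R$. Suppose that
$$\int vv^Td\nu\preceq I,\qquad\mathbb E\psi(g)=\mathbb E[g\,\psi(g)]=0,\qquad\|\psi\|_{32}+\|\psi'\|_{32}\le1,\tag{8.3}$$
and put $\Psi(z)=\int v\,\psi(\langle v,z\rangle)\,d\nu$.

**Lemma 8.3.** *Let $F=G_{1/16}\phi$ with $\phi\in\mathcal F$. For $0<t\le1$ and $|s|\le\sqrt t$,*
$$\mathbb EF\big(\sqrt tZ+s\Psi(Z)\big)-\mathbb EF(\sqrt tZ)\le Cs^2+C|s|\,t\,d^{1/8}.$$

*Proof.* Write $Z_v=\langle v,Z\rangle$, $\eta=\sqrt tZ+s\Psi(Z)$ and $F_{vv}=\partial_v^2F\ge0$. Define
$$\Gamma=\int vv^T\psi'(Z_v)\,d\nu,\qquad\Theta=\int vv^T\psi^\sharp(Z_v)\,d\nu.$$
The Jacobian of $\eta$ with respect to $Z$ is $\sqrt tI+s\Gamma$.

We need three estimates. First, the total mass of $\nu$ is at most $d$, and (8.2) gives $\int F_{vv}\,d\nu\le\operatorname{tr}\nabla^2F\le4$.

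Second, for a unit vector $x$ the measure $\langle v,x\rangle^2d\nu$ has mass at most one. Hence $\|\Gamma\|^{16}\le\int|\psi'(Z_v)|^{16}d\nu$, and $\mathbb E\|\Gamma\|^{16}\le d$.

Third, $F_{vv}$ is obtained by applying $G_{1/32}$ to $\partial_v^2G_{1/32}\phi$, which takes values in $[0,\sqrt{32}]$. Differentiating the Gaussian kernel and using Hölder's inequality gives $\|\nabla F_{vv}\|\le CF_{vv}^{15/16}$.

Now let $q$ be any family of functions, indexed like $\psi$, with $\|q\|_{16}\le C$. Put $\bar q=q-\mathbb Eq(g)$. Apply Lemma 7.2 in the direction $v$, and then Hölder's inequality with respect to $\nu$:
$$\begin{aligned}\Big|\int\mathbb E[F_{vv}(\eta)\bar q(Z_v)]\,d\nu\Big|&\le C\sqrt t\,\mathbb E\Big[(1+\|\Gamma\|)\int|\bar q^\sharp(Z_v)|F_{vv}(\eta)^{15/16}d\nu\Big]\\&\le C\sqrt t\,\mathbb E\Big[(1+\|\Gamma\|)\Big(\int|\bar q^\sharp(Z_v)|^{16}d\nu\Big)^{1/16}\Big]\le C\sqrt t\,d^{1/8}.\end{aligned}\tag{8.4}$$

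By convexity and Lemma 7.2, the quantity to be bounded is at most
$$s\,\mathbb E\langle\nabla F(\eta),\Psi(Z)\rangle=s\sqrt t\,\mathbb E\operatorname{tr}\big(\nabla^2F(\eta)\Theta\big)+s^2\,\mathbb E\operatorname{tr}\big(\nabla^2F(\eta)\Gamma\Theta\big).$$
Since $\mathbb E\psi^\sharp(g)=0$, (8.4) bounds the first term by $C|s|td^{1/8}$.

For the second term, $\nabla^2F\succeq0$ gives $2|\operatorname{tr}(\nabla^2F\,\Gamma\Theta)|\le\operatorname{tr}(\nabla^2F(\Gamma^2+\Theta^2))$. The Cauchy–Schwarz inequality and (8.3) give
$$\Gamma^2+\Theta^2\preceq\int vv^Tq(Z_v)\,d\nu,\qquad q=(\psi')^2+(\psi^\sharp)^2.$$
By (8.4), the second term is at most $Cs^2(1+\sqrt t\,d^{1/8})$. Finally, $s^2\sqrt t\le|s|t$. ∎

*Proof of Proposition 8.1.* Let $M\ge16$ be an absolute constant to be chosen in Step 4, and let $h_0$ be small in terms of $M$. Until Step 4, the constants $C$ do not depend on $M$. Put
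$$\sigma=Mh,\qquad J=\lceil2nh\rceil,\qquad N=\lceil n/4\rceil,\qquad t_j=\sigma^2+j/(2n).$$
Then $h\le t_J\le3h$ and $J+N\le n/2$.

Let $\alpha$ be an independent scalar equal to $2$ with probability $1/8$ and to $0$ otherwise. The vector $\xi'=\alpha\xi+Z/\sqrt{2n}$ has the same moments of orders one, two and three as $\xi$. Let $B_j$ be a sum of $j$ further independent copies of $\alpha\xi$. For $n/2\le m\le n$ and $0\le j\le J$, set
$$Y_{m,j}=W_{m-j}+B_j+\sqrt{t_j}\,Z.$$
In law, $Y_{m,j+1}$ is obtained from $Y_{m,j}$ by replacing one copy of $\xi$ by a copy of $\xi'$.

*Step 1: amplification.* We construct $\widetilde W_m=U_m+Z/4$, not depending on $\phi$, such that $U_m$ is centered, $\mathbb E\|U_m\|^2\le Cd$, and
$$|\mathbb E\phi(Y_{m,J})-\mathbb E\phi(\widetilde W_m)|\le Ch^2\qquad\text{for all }\phi\in\mathcal F.\tag{8.5}$$

Write $Y_{m,J}=B+W_N+\sqrt{t_J}Z$, where $B$ is centered, independent of the other terms, and $\mathbb E\|B\|^2\le d$. Put $u(x,V)=\mathbb EG_V\phi(x+B)$. Let $(a_i,b_i)$ be independent copies of the pair in Lemma 8.2, and define
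$$V_j=t_JI+\sum_{i\le j}b_i\xi_i\xi_i^T,\qquad\tau=\min\Big\{j:\lambda_{\min}(V_j)<\frac h2+\frac j{4n}\Big\}.$$
We have $\mathbb EV_j=(t_J+j/(2n))I$. Apply Lemma 7.3 with $\Xi_i=-b_i\xi_i\xi_i^T$, $r=Ch^2$, $v=Ch^2/n$, $\theta=c/h^2$ and $x=h/2$. It gives
$$\mathbb P(\tau\le N)\le de^{-c/h}\le Ch^2.$$
Also $V_{j\wedge\tau}\succeq(h/4)I$, because each increment has norm at most $Ch^2$.

Let $a_i'=a_i$ for $i\le\tau$ and $a_i'=1$ for $i>\tau$. Define
$$e_j=\mathbb Eu\Big(\sum_{i\le j}a_i'\xi_i+\sum_{j<i\le N}\xi_i,\;V_{j\wedge\tau}\Big),$$
so that $e_0=\mathbb E\phi(Y_{m,J})$. To bound $e_j-e_{j-1}$, condition on all variables with index different from $j$. The event $\{j\le\tau\}$ is then determined, and only this event contributes.

On this event we compare $\mathbb E\chi_{a_j,b_j}(1)$ with $\mathbb E\chi_{1,0}(1)$, where
$$\chi_{a,b}(s)=u(x+sa\xi_j,\;V+s^2b\,\xi_j\xi_j^T),\qquad0\le s\le1,$$
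and $x$ and $V\succeq(h/2)I$ are fixed. By the heat equation, the derivative of $\chi_{a,b}$ is obtained by applying $a\partial_{\xi_j}+sb\,\partial_{\xi_j}^2$ to $u$. Hence
$$\chi_{a,b}^{(k)}(0)=H_k(a,b)\,\partial_{\xi_j}^ku(x,V),$$
and $\chi_{a,b}^{(15)}(s)$ is a combination, with bounded coefficients, of the derivatives $\partial_{\xi_j}^lu$ with $15\le l\le30$.

The Taylor terms of order one have mean zero. Those of orders $2,\dots,14$ have equal means, since $H_k(1,0)=1$. By Lemma 7.1, the remainders are at most
$$C\sum_{l=15}^{30}\|\xi_j\|^lh^{-(l-1)/2}\le C\|\xi_j\|^2h^6.$$
Therefore $|e_N-e_0|\le Cdh^6\le Ch^2$.

Let $\widetilde V=V_{N\wedge\tau}+\frac1{16}\mathbf 1\{\tau\le N\}I$. Then $\widetilde V\succeq I/16$. By (8.2), using $\widetilde V$ in $e_N$ changes it by at most $\mathbb P(\tau\le N)$. So (8.5) holds with
$$U_m=B+\sum_{i\le N}a_i'\xi_i+(\widetilde V-I/16)^{1/2}Z',$$
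where $Z'$ is an independent copy of $Z$. The terms $a_i'\xi_i$ are martingale differences and $a,b$ are bounded. Thus $U_m$ is centered and $\mathbb E\|U_m\|^2\le Cd$.

For the remaining steps put
$$D_m=\sup_{\phi\in\mathcal F}|\mathbb E\phi(W_m)-\mathbb E\phi(\widetilde W_m)|.$$
The Lipschitz bound gives $D_m\le C\sqrt d\le Ch^{-2}$.

*Step 2: the initial smoothing.* The function $s\mapsto\mathbb E\phi(W_m+sZ)$ is convex and is minimal at $0$. Hence
$$\begin{aligned}0\le\mathbb E\phi(Y_{m,0})-\mathbb E\phi(W_m)&\le\frac1M\big\{\mathbb E\phi(W_m+M\sigma Z)-\mathbb E\phi(W_m)\big\}\\&\le\frac{2D_m}M+2M^3h^2.\end{aligned}\tag{8.6}$$
In the last line we replaced $W_m$ by $\widetilde W_m$ and used $\operatorname{tr}\nabla^2G_{1/16}\phi\le4$.

*Step 3: one replacement.* Fix $t\in[\sigma^2,1]$. For a vector $\zeta\ne0$ put $v=\zeta/\|\zeta\|$ and $r=\|\zeta\|/\sqrt t$. A Gaussian change of measure gives
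$$G_t\phi(x+\zeta)-G_t\phi(x)=\int_0^1\mathbb E\big[\langle\nabla\phi(x+\sqrt tZ),\zeta\rangle e^{srZ_v-s^2r^2/2}\big]ds.$$
Expand the exponential in Hermite polynomials. The remainder in the third-order Taylor expansion of $G_t\phi(x+\zeta)$ around $x$ equals
$$\mathbb E\big[\langle\nabla\phi(x+\sqrt tZ),\zeta\rangle\,k_r(Z_v)\big],\qquad k_r=\sum_{l\ge3}\frac{r^lH_l}{(l+1)!}.$$
Hypercontractivity gives
$$\|k_r\|_{32}+\|k_r'\|_{32}\le\sum_{l\ge3}\frac{(\sqrt{31}\,r)^l}{\sqrt{l!}}\le Cr^3e^{31r^2}.$$

Now let $\zeta$ be distributed as $\xi$ or as $\xi'$. Take $\psi=k_r/(Cr^3e^{31r^2})$, and let $\nu$ have density $c\,nh^{-2}\|\zeta\|^4e^{31r^2}$ with respect to the law of $\zeta$. We check (8.3). We have $31/t\le1/(8h^2)$ and, for every unit vector $y$,
$$\|\xi'\|^2\le h^2(8+\|Z\|^2/d),\qquad n\langle\xi',y\rangle^2\le8n\langle\xi,y\rangle^2+\langle Z,y\rangle^2.$$
Consequently,
$$n\,\mathbb E\big[\zeta\zeta^Th^{-2}\|\zeta\|^2e^{31r^2}\big]\preceq CI$$
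for both laws, and (8.3) holds for a suitable $c$. The Taylor remainder, averaged over $\zeta$, is therefore an absolute constant times
$$n^{-1}h^2t^{-3/2}\,\mathbb E\langle\nabla\phi(x+\sqrt tZ),\Psi(Z)\rangle.\tag{8.7}$$
The field $\Psi$ does not depend on $x$ or $\phi$.

Let $n/2+J\le m\le n$ and $0\le j<J$. Put $m'=m-j-1$, $t=t_j$ and $\phi_j=\mathbb E\phi(\cdot+B_j)\in\mathcal F$. For $s=\pm h$, convexity gives
$$\begin{aligned}s\,\mathbb E\langle\nabla\phi_j(W_{m'}+\sqrt tZ),\Psi(Z)\rangle&\le\mathbb E\phi_j\big(W_{m'}+\sqrt tZ+s\Psi(Z)\big)-\mathbb E\phi_j\big(W_{m'}+\sqrt tZ\big)\\&\le2D_{m'}+Ch^2+Ch^{1/2}t.\end{aligned}$$
For the second line, condition on $Z$ and replace $W_{m'}$ by an independent copy of $\widetilde W_{m'}$. Then apply Lemma 8.3 to $\phi_j(\cdot+U_{m'})$, using $d^{1/8}\le h^{-1/2}$.

The first three moments of $\xi$ and $\xi'$ agree. So (8.7), applied to $\phi_j$ at $x=W_{m'}$, yields
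$$|\mathbb E\phi(Y_{m,j+1})-\mathbb E\phi(Y_{m,j})|\le\frac{Ch^2}{n\,t_j^{3/2}}\Big(\frac{D_{m'}}h+h+\frac{t_j}{\sqrt h}\Big).\tag{8.8}$$

*Step 4: iteration.* Comparison with integrals gives
$$\frac1n\sum_{j<J}t_j^{-3/2}\le\frac5\sigma,\qquad\frac1n\sum_{j<J}t_j^{-1/2}\le C\sqrt h.$$
Adding (8.5), (8.6) and (8.8), we obtain for $n/2+J\le m\le n$
$$D_m\le\frac CM\max_{m-J\le m'\le m}D_{m'}+CM^3h^2.$$
Fix $M$ so that $C/M\le1/2$. This inequality can be iterated $\lfloor n/(2J)\rfloor\ge c/h$ times. It gives $D_n\le Ch^2+2^{-c/h}Ch^{-2}\le Ch^2$. Take $\widetilde W=\widetilde W_n$. ∎

### 8.2. From convex functions to convex sets

**Proposition 8.4.** *Under (8.1), $\Delta_{\mathscr C}(W,\widetilde W)\le Cd^{1/4}h$.*

*Proof.* Let $A\ne\emptyset,\mathbb R^d$ be convex, with support function $\beta$. Suprema over $v$ below are taken over unit vectors with $\beta(v)<\infty$. The signed distance
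$$\varrho(x)=\sup_v\{\langle v,x\rangle-\beta(v)\}$$
is convex and $1$-Lipschitz, and $\|\nabla\varrho\|=1$ almost everywhere. Put $L=1+\mathbb E\varrho_+(W)$.

*Step 1: a tail bound.* If $\phi$ is convex and $1$-Lipschitz, then $\phi/\sqrt d\in\mathcal F$. Hence
$$|\mathbb E\phi(W)-\mathbb E\phi(\widetilde W)|\le C\sqrt d\,h^2\le C.\tag{8.9}$$
The Efron–Stein inequality (Boucheron, Lugosi and Massart, 2013, Theorem 3.1) and convexity give, for an independent copy $(\tilde\xi_i)$,
$$\operatorname{Var}\varrho_+(W)\le\sum_i\mathbb E\langle\nabla\varrho_+(W),\xi_i-\tilde\xi_i\rangle^2\le\mathbb E\Big\|\sum_i\xi_i\xi_i^T\Big\|+1\le C.$$
Here $\nabla\varrho_+$ is a subgradient. The last bound follows from Lemma 7.3 with $\theta=1/(2h^2)$, since $h^2\log d\le C$.

We claim that
$$\mathbb P(\varrho(\widetilde W)\le L/4+1)\le C/L.\tag{8.10}$$
We may assume $L\ge20$. Applying (8.9) to $(\varrho-0.3L)_+$ and $(\varrho-0.6L)_+$ gives
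$$\mathbb P(\varrho(\widetilde W)\le0.3L)\le\mathbb P(\varrho(W)\le0.6L)+C/L.$$
Chebyshev's inequality now proves (8.10).

*Step 2: a convex function adapted to $A$.* Define
$$\Lambda(x)=\sup_v\frac{\langle v,x\rangle-\beta(v)}{L+|\beta(v)|},\qquad w(y)=\sup_v\frac{\langle v,y\rangle_+}{L+|\beta(v)|}.$$
Then $\{\Lambda<0\}\subset A\subset\{\Lambda\le0\}$ and $\Lambda(x+y)-\Lambda(x)\le w(y)$. Moreover, $w\le1+\varrho_+/L$. Since $U$ is centered, Jensen's inequality and (8.9) give
$$\mathbb Ew(Z)/4\le\mathbb Ew(\widetilde W)\le C.$$
Hence $c(\Lambda-x)_+\in\mathcal F$ for every real $x$.

Put $s=hd^{-1/4}\le1/8$. The indicator of $A$ lies between the functions
$$1-\frac{(\Lambda+s)_+-\Lambda_+}s\qquad\text{and}\qquad1-\frac{\Lambda_+-(\Lambda-s)_+}s.$$
These differ only where $|\Lambda|<s$. By Proposition 8.1,
$$|\mathbb P(W\in A)-\mathbb P(\widetilde W\in A)|\le Ch^2/s+\mathbb P(|\Lambda(\widetilde W)|<s).\tag{8.11}$$
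It remains to bound the last probability by $Cs\sqrt d$.

*Step 3: the shape of the boundary layer.* Let $|\Lambda(x)|<s$ and put $r=2sL\le L/4$.

The convex set $\bigcup_{|\lambda-1|\le s}\lambda A$ has support function $\beta+s|\beta|$. Since $\Lambda(x)<s$, the point $x$ lies within distance $sL$ of this set. So $\varrho(x/\lambda)\le r$ for some $\lambda\in[1-s,1+s]$.

Since $\Lambda(x)>-s$, there are $v$ and $\lambda'\in[1-s,1+s]$ with $\langle v,x\rangle>\lambda'\beta(v)-sL$. So $\varrho(x/\lambda')\ge-r$. By continuity, $|\varrho(x/\lambda'')|\le r$ for some $\lambda''\in[1-s,1+s]$.

On each ray from the origin, $\{|\varrho|\le r\}$ is a union of at most two intervals. Therefore
$$\{|\Lambda|<s\}\subset\{|\varrho|\le r\}\cup E,$$
where the Borel set $E=\{|\Lambda|<s,\ |\varrho|>r\}$ meets each ray in a set of length at most $16s$ in the variable $\log\|x\|$.

*Step 4: the probability of the boundary layer.* Condition on $U=y$, and let $p$ be the density of $T=y+Z/4$.

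In the coordinates $(\omega,z)=(x/\|x\|,\log\|x\|)$ the density is $e^{dz}p(e^z\omega)$. Its supremum in $z$ is at most the integral of the absolute value of its $z$-derivative. Hence
$$\mathbb P(T\in E)\le16s\,\mathbb E\big|d-\|Z\|^2-4\langle y,Z\rangle\big|\le Cs(\sqrt d+\|y\|).\tag{8.12}$$

Next fix a unit vector $\omega$ and a line parallel to it. By convexity, the integral of $\mathbf 1\{|\varrho|\le r\}|\partial_\omega\varrho|$ along the line is at most $4r$. The conditional law of $T$ on the line is normal with variance $1/16$. Its density at any point is at most $C$ times the mass of the segment of radius one around that point. If $\varrho\le r$ at the point, this segment lies in $\{\varrho\le r+1\}$. Thus
$$\mathbb E\big[\mathbf 1\{|\varrho(T)|\le r\}|\partial_\omega\varrho(T)|\big]\le Cr\,\mathbb P(\varrho(T)\le r+1).$$
The average of $|\partial_\omega\varrho|$ over uniform $\omega$ is at least $c/\sqrt d$ almost everywhere. Therefore
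$$\mathbb P(|\varrho(T)|\le r)\le Cr\sqrt d\;\mathbb P(\varrho(T)\le r+1).\tag{8.13}$$

Average (8.12) and (8.13) over $U$, and use (8.10) and $\mathbb E\|U\|\le C\sqrt d$. This gives $\mathbb P(|\Lambda(\widetilde W)|<s)\le Cs\sqrt d$. Both terms in (8.11) are then at most $Cd^{1/4}h$. ∎

### 8.3. Proofs of Theorems 2.1 and 2.2

By affine invariance we take $\mu=0$ and $\Sigma=I$. We may also assume that $\varepsilon$ is below a small absolute constant. Note that $d/n\le\varepsilon^2$.

Call a random vector $R$ *regular* if $\Delta_{\mathscr C}(R,U+Z/32)\le C\varepsilon$ for some $U$ independent of $Z$. Regularity is preserved by adding an independent vector and by taking mixtures. If $R$ is regular and $A\in\mathscr C$, there is a smooth test function $f$ with values in $[0,1]$ such that
$$\sup_x|\mathbb P(R+x\in A)-f(x)|\le C\varepsilon.\tag{8.14}$$

For a random vector $X$ put $\tilde X=X\mathbf 1\{\|X\|\le K\sqrt d\}$. Call the law of $X$ *admissible* if
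$$\mathbb P(\|X\|\le K\sqrt d)\ge\tfrac12,\qquad\mathbb E\tilde X\tilde X^T\succeq\tfrac58I,\qquad\|\mathbb E\tilde X\|\le\tfrac13.\tag{8.15}$$
A standardized law in $\mathcal P_d(K)$ satisfies these inequalities with the better constants $3/4$, $3/4$ and $1/4$. This follows from (2.1) and the Markov and Cauchy–Schwarz inequalities.

**Lemma 8.5.** *If $X_1,\dots,X_k$ are i.i.d. with an admissible law and $k\ge n/4$, then $n^{-1/2}\sum_{i\le k}X_i$ is regular.*

*Proof.* Let $Q$ be the law of $X_1$ given $\|X_1\|\le K\sqrt d$, with mean $\mu_Q$ and covariance $\Sigma_Q$. By (8.15), $\Sigma_Q\succeq(\frac58-\frac29)I\succeq I/4$.

Condition on which of the $X_i$ have norm at most $K\sqrt d$. Except with probability $C/n$, at least $m=\lceil n/16\rceil$ of them do. These are i.i.d. with law $Q$ and are independent of the others.

For $m$ of them, the vectors $\xi_i=(m\Sigma_Q)^{-1/2}(X_i-\mu_Q)$ satisfy (8.1), with $m$ in place of $n$ and $h=16K\sqrt{d/n}$. Proposition 8.4 applies with error $Cd^{1/4}h\le C\varepsilon$. On the original scale, its Gaussian component has covariance $m\Sigma_Q/(16n)\succeq I/1024$. ∎

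Theorem 2.1 is the case $k=n$.

For Theorem 2.2, split both sums into halves, $S_n=R_1+R_2$ and $S_n'=R_1'+R_2'$, with all four terms independent. Each term is regular. Apply (8.14) to $R_1$, and Lemma 7.4 with $L\le2\varepsilon^4$. This gives
$$\Delta_{\mathscr C}(R_1+R_2,\,R_1+R_2')\le C\varepsilon.$$
The regularity of $R_2'$ gives in the same way $\Delta_{\mathscr C}(R_1+R_2',\,R_1'+R_2')\le C\varepsilon$. ∎

## 9. Proofs for Sections 4–6

*Proof of Theorem 4.1.* As before, assume that $\mu=0$, $\Sigma=I$ and $\varepsilon$ is small. Fix $A\in\mathscr C$.

*Step 1: admissibility of empirical laws.* The empirical law of $m\ge n/3$ of the observations is admissible except with probability $C\varepsilon^2$. Indeed, by Chebyshev's inequality the first and third conditions in (8.15) fail with probability at most $Cd/n$. For the second, apply Lemma 7.3 with $\Xi_i=-\tilde X_i\tilde X_i^T$, $r=v=K^2d$, $\theta=1/(16K^2d)$ and $x=m/16$. The failure probability is at most
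$$de^{-cn/(K^2d)}=de^{-c\sqrt d/\varepsilon^2}\le C\varepsilon^4.$$
Such events contribute at most $C\varepsilon^2$ to the mean square error, so we may disregard them.

*Step 2: Poisson weights.* Let $N\sim\mathrm{Poisson}(n)$ be independent of everything else, and put
$$S^\circ=n^{-1/2}\sum_{j\le N}(X_j^*-\bar X)+\frac{N-n}{\sqrt n}\bar X=n^{-1/2}\sum_{i\le n}e_iX_i.$$
Here $e_i+1$ counts how often the index $i$ occurs in the first $N$ draws. The $e_i$ are i.i.d. centered Poisson(1) variables, independent of the data, with $\mathbb Ee_i^2=\mathbb Ee_i^3=1$.

Condition on data with an admissible empirical law, and let $m=\lceil n/2\rceil$. Then $\mathbb P(N<m)\le4/n$. On $\{N\ge m\}$, both $S_n^*$ and $S^\circ$ contain the term $n^{-1/2}\sum_{j\le m}(X_j^*-\bar X)$, which is regular by Lemma 8.5. Let $f$ be the corresponding function in (8.14).

Write $\hat\Sigma$ for the empirical covariance and $\hat m_3=n^{-1}\sum_i\|X_i-\bar X\|^3$. By Lemma 7.1, adding one more centered draw to the argument of $f$ changes its expectation by at most
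$$C\big(\|\hat\Sigma\|_{\mathrm F}/n+\hat m_3/n^{3/2}\big).$$
Since $f$ is $C$-Lipschitz and $\mathbb E|N-n|\le\sqrt n$,
$$|\mathbb P^*(S_n^*\in A)-\mathbb P^*(S^\circ\in A)|\le C\Big(\varepsilon+\frac{\|\hat\Sigma\|_{\mathrm F}}{\sqrt n}+\frac{\hat m_3}n+\|\bar X\|\Big).$$
By (2.1), $\mathbb E\|X_1\|^4\le K^2d^2$. Hence
$$\mathbb E\|\hat\Sigma\|_{\mathrm F}^2\le d+K^2d^2/n,\qquad\mathbb E\hat m_3^2\le CK^4d^3,\qquad\mathbb E\|\bar X\|^2=d/n.$$
The right side above therefore has $L^2$ norm at most $C\varepsilon$. It remains to prove the theorem with $S^\circ$ in place of $S_n^*$.

*Step 3: two resamples.* Split the indices into halves $I_1,I_2$. For $l=1,2$, put
$$R_l^\circ=n^{-1/2}\sum_{i\in I_l}e_iX_i.$$
Let $R_l$ be the corresponding partial sum, with no weights, of a fresh sample from $P$ that is independent of everything else. We claim that every nonrandom smooth test function $f$ with values in $[0,1]$ satisfies
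$$\mathbb E\big(\mathbb E^*f(R_l^\circ)-\mathbb Ef(R_l)\big)^2\le C\varepsilon^2.\tag{9.1}$$

Put $\bar f=f-\mathbb Ef(R_l)$. Then $F(x,y)=\bar f(x)\bar f(y)$ is a smooth test function on $\mathbb R^{2d}$. With $(e_i')$ an independent copy of $(e_i)$, the left side of (9.1) equals
$$\mathbb EF\Big(n^{-1/2}\sum_{i\in I_l}(e_iX_i,\,e_i'X_i)\Big).$$
The vectors $(e_iX_i,e_i'X_i)$ are i.i.d. Their first three moments agree with those of $(X,X')$, where $X,X'$ are independent with law $P$. Their sixth moment is at most $CK^4d^3$. For sums of copies of $(X,X')$, the expectation of $F$ is $(\mathbb E\bar f(R_l))^2=0$. Lemma 7.4 now proves (9.1).

*Step 4: replacing the two halves.* The vector $R_1$ is regular. By (8.14) and (9.1),
$$\mathbb E\big(\mathbb P^*(R_1+R_2^\circ\in A)-\mathbb P(R_1+R_2\in A)\big)^2\le C\varepsilon^2.$$

Next fix the observations with indices in $I_2$, and suppose that their empirical law is admissible. Up to a fixed shift, $\sqrt nR_2^\circ$ is a sum of a Poisson($|I_2|$) number of draws from this law. That number is at least $n/4$ except with probability $C/n$. By Lemma 8.5, $R_2^\circ$ is conditionally regular.

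The resulting function in (8.14) does not depend on the observations in $I_1$. So (9.1) applies conditionally and gives
$$\mathbb E\big(\mathbb P^*(R_1^\circ+R_2^\circ\in A)-\mathbb P^*(R_1+R_2^\circ\in A)\big)^2\le C\varepsilon^2.$$
Since $S^\circ=R_1^\circ+R_2^\circ$ and $R_1+R_2$ has the law of $S_n$, the proof is complete. ∎

*Proof of Theorem 5.1.* Put $b^2=\min\{K^2d^{3/2}/10,\,n\}\ge1$. For $0<p\le1/(10b^2)$, let $P_p$ be the following law with independent coordinates. The first coordinate is $T=(1+b^2B)^{1/2}g$ with $B\sim\mathrm{Bernoulli}(p)$, and the others are Rademacher.

We check (2.1). Since $\operatorname{Var}T\ge1$, we have $\|Y\|^2\le T^2+d-1$. Also $\mathbb ET^6\le15+12b^4$. Hence
$$\mathbb E\|Y\|^6\le60+48b^4+4d^3\le K^4d^3.$$
The matrix in (2.1) is diagonal by symmetry, and $\|Y\|>K\sqrt d$ implies $T^2>15$. Its entries are therefore at most
$$\mathbb E[T^2\mathbf 1\{T^2>15\}]\le\mathbb Eg^8/15^3+p(1+b^2)\le1/4.$$
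So $P_p\in\mathcal P_d(K)$.

Take $p_0=1/(20b^2)$ and $p_1=p_0(1+b/\sqrt n)$. Then
$$\frac{n(p_1-p_0)^2}{p_0(1-p_0)}\le\frac1{19}.$$
The two laws of $(B_1,\dots,B_n)$ are thus within total variation $1/2$, and so are the two laws of the sample.

Let $\chi(v)=\mathbb P(|g|\le v^{-1/2})$. Under $P_p$ we have $\mathbb P(S_n\in A)=\mathbb E\chi(1+b^2N/n)$ with $N\sim\mathrm{Bin}(n,p)$. The derivative in $p$ equals
$$n\,\mathbb E\big[\chi(V+b^2/n)-\chi(V)\big],\qquad V=1+b^2N'/n,\quad N'\sim\mathrm{Bin}(n-1,p).$$
The function $\chi$ is decreasing, $\chi'\le-c$ on $[1,3]$, and $\mathbb P(V\le2)\ge0.9$. So the derivative is at most $-cb^2$. The two values of $\mathbb P(S_n\in A)$ therefore differ by at least $cb/\sqrt n\ge c\min\{1,\varepsilon\}$. Le Cam's two-point bound completes the proof. ∎

*Proof of Theorem 5.2.* Let $X=(x_1,\dots,x_d)$ have a law in $\mathcal B_d$, and put $\ell=\sum_jx_j$. For a unit vector $u$,
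$$\|Y\|^2\le Cd(1+\ell),\qquad\langle Y,u\rangle^2\le C+Cd\,\ell\sum_jx_ju_j^2.$$
Since $\mathbb E(1+\ell)^3\le C$ and $\mathbb E[x_j(1+\ell)^3]\le C/d$, condition (2.2) holds with an absolute constant.

(i) Let $\varsigma^2=d^{-1}(1-d^{-1})$ and $T_j=S_{n,j}/\varsigma$. The $T_j$ are i.i.d., with $\mathbb ET_1^3\ge c\sqrt{d/n}$ and $\mathbb ET_1^8\le C$. The function $\chi(x)=x^4+x^3+x^2$ is convex. Put
$$A_n=\Big\{x:\sum_j\chi(x_j/\varsigma)\le d\,\mathbb E(T_1^4+T_1^2)\Big\}.$$
The means of $\sum_j\chi(\pm T_j)$ differ from this threshold by $\pm d\,\mathbb ET_1^3$, and their variances are $O(d)$. By Chebyshev's inequality,
$$\mathbb P(S_n\in A_n)+\mathbb P(-S_n\notin A_n)\le Cn/d^2\to0.$$

(ii) Put $\lambda=\lfloor n/d\rfloor\to\infty$ and $k=\min\{d,\lambda^2\}$. The assumption gives $k\asymp\lambda^2$. Define two priors with equal moments of orders $0,1,2$:
$$\pi_0=\tfrac14\delta_0+\tfrac34\delta_1,\qquad\pi_1=\tfrac34\delta_{1/2}+\tfrac14\delta_{3/2}.$$
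Under hypothesis $i$, the $j$th success probability is $\lambda_j/n$. Here $\lambda_j-\lambda$ are i.i.d. with law $\pi_i$ for $j\le k$, and $\lambda_j=\lambda$ for $j>k$. These laws belong to $\mathcal B_d$ for large $n$. The counts $N_j\sim\mathrm{Bin}(n,\lambda_j/n)$ are sufficient.

*The hypotheses are indistinguishable.* Let $L_s$ be the likelihood ratio of $\mathrm{Bin}(n,(\lambda+s)/n)$ to $\mathrm{Bin}(n,\lambda/n)$. Under the latter law,
$$\mathbb EL_sL_t=\Big(1+\frac{st}{\lambda(n-\lambda)}\Big)^n.$$
Hence
$$\mathbb E\Big(\int L_s\,d(\pi_1-\pi_0)\Big)^2=\sum_{l\ge3}\binom nl\frac{\big(\int s^l\,d(\pi_1-\pi_0)\big)^2}{(\lambda(n-\lambda))^l}=O(\lambda^{-3}).$$
Since $\int L_s\,d\pi_0\ge1/4$, the $\chi^2$ divergence between the two marginal laws of one count is $O(\lambda^{-3})$. For $k$ counts it is $O(k\lambda^{-3})\to0$.

*The mean absolute deviations differ.* Let $b_l(s)$ be the probabilities of $N\sim\mathrm{Bin}(n,s/n)$, and put $M(s)=\mathbb E|N-s|=2\mathbb E(s-N)_+$. For $s\in[\lambda,\lambda+2]$, de Moivre's summation formula gives
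$$M(s)=M_0(s)+2(s-\lambda-1)_+\,b_{\lambda+1}(s),\qquad M_0(s)=2(\lambda+1)(1-s/n)\,b_{\lambda+1}(s).$$
The function $M_0$ is proportional to $s^{\lambda+1}(n-s)^{n-\lambda}$. On this interval the first two derivatives of $\log M_0$ are $O(\lambda^{-1})$, and the third is $O(\lambda^{-2})$. Since $M_0=O(\sqrt\lambda)$, we get $M_0'''=O(\lambda^{-3/2})$.

Put $m_i=\int M(\lambda+s)\,d\pi_i(s)$. By the matching of moments and Stirling's formula,
$$m_1-m_0=\tfrac14b_{\lambda+1}(\lambda+\tfrac32)+O(\lambda^{-3/2})\sim\tfrac14(2\pi\lambda)^{-1/2}.$$

*The target probabilities differ.* Take
$$A_n=\Big\{x:\sqrt n\sum_{j\le k}|x_j|\le km_0\Big\},$$
so that $S_n\in A_n$ means $\sum_{j\le k}|N_j-\lambda_j|\le km_0$. Given the $\lambda_j$, these terms are independent. Their variances are $(1-2/\pi+o(1))\lambda$, and their third absolute central moments are $O(\lambda^{3/2})$.

The function $M$ is $2$-Lipschitz. So under hypothesis $i$ the conditional mean of the sum is $km_i+O_{\mathbb P}(\sqrt k)$. With $\Phi$ the standard normal distribution function, the central limit theorem gives
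$$\mathbb P(S_n\in A_n\mid\lambda_1,\dots,\lambda_k)=\Phi\Big(\frac{k(m_0-m_i)}{\sqrt{(1-2/\pi)k\lambda}}\Big)+o_{\mathbb P}(1).$$
For $i=0$ this tends to $1/2$. For $i=1$ the argument of $\Phi$ is negative and of order $\sqrt k/\lambda\asymp1$. The targets are thus separated by a positive constant, while the laws of the data merge in total variation. The Bayes risk of every estimator is therefore bounded away from zero. ∎

*Proof of Corollary 6.1.* We may assume $\varepsilon\le1$. Let $F$ and $F^*$ be the distribution functions of $f(S_n)$ and, given the data, of $f(S_n^*)$.

The assumption on $f$ implies that $\{f=t\}$ lies in the boundary of the convex set $\{f\le t\}$. So it has Lebesgue measure zero. Theorem 2.1, applied to $\{f\le t\}$ and $\{f<t\}$, shows that the jumps of $F$ are at most $C_1\varepsilon$ for an absolute constant $C_1$.

Put $\eta=\varepsilon^{2/3}$. Let $t_+$ and $t_-$ be the quantiles of $F$ at the levels $1-\alpha+\eta$ and $1-\alpha-\eta-C_1\varepsilon$. If a level lies outside $(0,1)$, the corresponding side of the claim is trivial. We have
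$$F(t_+)\ge1-\alpha+\eta,\qquad F(t_-)\le1-\alpha-\eta.$$
By Theorem 4.1 and Chebyshev's inequality, $|F^*(t_\pm)-F(t_\pm)|<\eta$ except with probability $C\varepsilon^2/\eta^2=C\eta$. Outside that event, $t_-\le q_\alpha^*\le t_+$. Hence
$$F(t_-)-C\eta\le\mathbb P(f(S_n)\le q_\alpha^*)\le F(t_+)+C\eta.$$
Both $F(t_-)$ and $F(t_+)$ are within $C\eta$ of $1-\alpha$. ∎
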